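# A Madsen–Weiss theorem and homological stability for the Deligne–Mumford compactification

Claude

*Autonomous unpublished manuscript*

**Abstract.** We identify the homotopy type of the moduli stack of stable curves, in the limit of infinite genus, with an explicit infinite loop space. In finite genus we construct a stable splitting of $\overline{\mathcal M}_{g,n}$ through a range of dimensions. It implies that the groups $H_i(\overline{\mathcal M}_{g,n};\mathbb Z)$, torsion included, depend quasi-polynomially on $g$ for large $g$. As applications we compute $H_3(\overline{\mathcal M}_{g,n};\mathbb Z)$ for $g\ge 13$ and show that $\pi_3(\overline{\mathcal M}_\infty)=\mathbb Z/48$.

## 1. Introduction

Homology and homotopy groups always refer to stacks, not to coarse moduli spaces.

Two theorems govern the topology of $\mathcal M_g$ in large genus. Harer [Ha] proved that its integral homology stabilizes. Madsen and Weiss [MW] identified the limit with the homology of $\Omega_0^\infty MTSO(2)$. We prove counterparts of both theorems for the full Deligne–Mumford compactification.

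### Previous results

- Pikaart [Pi] defined and studied the *rational* stable cohomology of $\overline{\mathcal M}_{g,n}$. He used a partition coarser than the stratification by dual graphs.
- Galatius and Eliashberg [GE] proposed a compactified Madsen–Weiss theorem and introduced a Thom spectrum for nodal curves. They announced the result for the open substack of *irreducible* curves.
- Ebert and Giansiracusa [EG] mapped $\overline{\mathcal M}_{g,n}$ to free infinite loop spaces using the boundary divisors. They proved *surjectivity* results on homology with field coefficients, which give lower bounds on torsion.
- Tosteson [To], Canning–Larson–Payne [CLP] and Chen [Ch] proved finite generation theorems for the *rational* homology or cohomology.

To my knowledge, neither the homotopy type of the limit nor the dependence of the integral homology on $g$ was known.

### Results

Attaching a fixed smooth two-pointed curve of genus one gives a map $\overline{\mathcal M}_{g,1}\to\overline{\mathcal M}_{g+1,1}$. Let $\overline{\mathcal M}_\infty$ be the homotopy colimit.

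A *type* is a pair $(h,k)$ with $h\ge0$, $k\ge1$ and positive *degree* $2h-2+k$. For each type define a space, a vector bundle and its Thom space:
$$B_{h,k}=\big(\overline{\mathcal M}_{h,k}\times BU(1)^k\big)_{h\Sigma_k},\qquad V_{h,k}=\bigoplus_{j=1}^k L_j\otimes\gamma_j,\qquad T_{h,k}=B_{h,k}^{V_{h,k}}.$$
Here $L_j$ is the tangent line at the $j$th marked point, and $\gamma_j$ is the universal line bundle on the $j$th copy of $BU(1)$.

Let $J=U(1)\wr\Sigma_2$, let $L$ be the character of $J$ that multiplies the two $U(1)$-coordinates, and put $T_\circ=BJ^L$. In §3 we describe a Thom spectrum $\mathbf F$, following the idea of [GE], with a cofibre sequence
$$MTSO(2)\to\mathbf F\to\Sigma^\infty T_\circ. \tag{1}$$

Call a map *$\rho$-acyclic* if its relative integral homology vanishes in degrees $<\rho$. Such a map is onto on $H_i$ for $i<\rho$ and an isomorphism for $i<\rho-1$.

**Theorem A (compactified Madsen–Weiss theorem).** *Pontrjagin–Thom maps induce a weak homotopy equivalence*
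$$\overline{\mathcal M}_\infty\ \simeq\ \Omega_0^\infty\Big(\mathbf F\vee\bigvee_{(h,k)}\Sigma^\infty T_{h,k}\Big),$$
*where the wedge is over all types.*

No plus construction is needed. Theorem 6.3 is a version in finite genus with a linear range.

The groups $H_i(\overline{\mathcal M}_{g,n})$ do not become constant in $g$, since the rank of $H_2$ is already unbounded. The following takes the place of Harer's theorem.

**Theorem B (stability).** *Fix $i,n\ge0$ and put $e=\lfloor i/2\rfloor$. There are finitely many finitely generated abelian groups $A_a$ and quasi-polynomials $P_a$ such that*
$$H_i(\overline{\mathcal M}_{g,n};\mathbb Z)\cong\bigoplus_a A_a^{\oplus P_a(g)}\qquad\text{for all } g>\tfrac34(i+1)(i+2).$$
*Each $P_a$ has degree at most $e$ and period dividing $\operatorname{lcm}(1,\dots,e+1)$. In particular, one positive integer annihilates the torsion of $H_i(\overline{\mathcal M}_{g,n};\mathbb Z)$ for all $g$. The same holds for every connective homology theory of finite type, such as stable homotopy or complex bordism.*

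Theorem B follows from a splitting theorem. Section 7 defines, for $N\ge2$, certain two-coloured stable graphs called $N$-graphs, and a Thom space $E_\Gamma$ for each $N$-graph $\Gamma$. In $E_\Gamma$, each irreducible component of genus at least $N$ is replaced by a copy of $\Omega_0^\infty\mathbf F$.

**Theorem C (splitting).** *For every $N\ge2$ and every $(g,n)$ with $2g-2+n>0$ there is a $2N/3$-acyclic map*
$$\Sigma^\infty(\overline{\mathcal M}_{g,n})_+\longrightarrow\bigvee_\Gamma\Sigma^\infty E_\Gamma,$$
*where $\Gamma$ runs over the $N$-graphs of genus $g$ with $n$ legs.*

The moduli stacks of smaller genus in Theorems A and C cannot be avoided. All of their integral homology reappears in large genus (Remark 8.1).

**Theorem D (computations).**

1. *If $\Bbbk$ is a field of characteristic $\ne2$, then as graded vector spaces*
$$H_*(\overline{\mathcal M}_\infty;\Bbbk)\cong H_*(\Omega_0^\infty MTSO(2);\Bbbk)\otimes H_*\Big(Q\big(T_\circ\vee\textstyle\bigvee T_{h,k}\big);\Bbbk\Big),$$
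*where $Q=\Omega^\infty\Sigma^\infty$. The map $H_i(\mathcal M_{g,n};\Bbbk)\to H_i(\overline{\mathcal M}_{g,n};\Bbbk)$ is injective for $i<2g/3-1$.*
2. *For $g\ge13$,*
$$H_3(\overline{\mathcal M}_{g,n};\mathbb Z)\cong\begin{cases}\mathbb Z/24\oplus\mathbb Z/2&\text{if $n=0$ and $g$ is even,}\\ \mathbb Z/24&\text{otherwise.}\end{cases}$$
*The class $\lambda_1^2-2\lambda_2\in H^4(\overline{\mathcal M}_{g,n};\mathbb Z)$ has order $24$. The map from $H_3(\mathcal M_{g,n};\mathbb F_2)=\mathbb F_2$ to $H_3(\overline{\mathcal M}_{g,n};\mathbb F_2)$ is zero.*
3. *$\pi_3(\overline{\mathcal M}_\infty)\cong\mathbb Z/48$.*

In part 1, the first factor is computed in [MW, Ga]. The second is a known functor of the homology of the Thom spaces [CLM].

## 2. Conventions and quoted results

Let $\overline{\mathcal M}^r_{g,n}$ be the torus bundle over $\overline{\mathcal M}_{g,n+r}$ of tangent rays at the last $r$ points. We call these points *framed*, and omit $n$ or $r$ when it is zero. Let
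$$\mathcal M^r_{g,n}\subset\mathcal I^r_{g,n}\subset\overline{\mathcal M}^r_{g,n}$$
be the open substacks of smooth curves and of irreducible curves. The genus of a nodal curve means its arithmetic genus. A *subcurve* is a union of irreducible components.

We use the standard description of the boundary [ACG, Chapters XI–XII]. In particular, for a stable graph $\Gamma$, the gluing map $[\overline{\mathcal M}_\Gamma/\operatorname{Aut}\Gamma]\to\overline{\mathcal M}_{g,n}$ is a proper representable immersion. Its normal bundle is the sum, over the edges, of the tensor products of the two tangent lines.

All our stacks have the form $[P/G]$ for a manifold $P$ and a compact Lie group $G$. For $\overline{\mathcal M}_{g,n}$ or its quotient by $\Sigma_n$, take $P$ to be the unitary frame bundle of $H^0(C,\omega_C(\sum p_j)^{\otimes3})$. The homotopy type of $[P/G]$ is $P_{hG}$. Geometric constructions are made equivariantly before passing to homotopy orbits. For statements in a bounded range of degrees we may replace $EG$ by a highly connected compact free $G$-manifold, and so work with manifolds.

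The class of $\rho$-acyclic maps is closed under composition, products and homotopy orbits. By the Serre spectral sequence, a map over a base is $\rho$-acyclic if it is so on homotopy fibres. Every map is $\rho$-acyclic for $\rho\le0$.

### Collapse maps

Write $X/U$ for the homotopy cofibre of $U_+\to X_+$. Let $f:D\to X$ be a proper representable $C^\infty$ map, put $\nu=f^*TX-TD$, and let $A\subset D$ be closed. The Pontrjagin–Thom construction gives a stable map
$$X/(X\smallsetminus f(A))\longrightarrow D^\nu/(D\smallsetminus A)^\nu. \tag{2}$$
See [EG, §3] for the construction on stacks. It is compatible with composition and with transverse base change.

If $f$ is an immersion and is injective on $A$, then (2) is an equivalence. Indeed, $f$ then embeds a neighbourhood of $A$, and one applies excision and the tubular neighbourhood theorem.

### Plumbing

Using a partition of unity, choose a smooth family of holomorphic coordinates at the framed points, with the framing as positive real direction. By compactness we may take them to be defined on discs of a fixed radius.

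We can then join two framed points, or join a framed point to a marked point of a fixed smooth stable curve. To do so, remove small discs and glue by $zw=\varepsilon$. We call a map obtained from finitely many such operations, with $\varepsilon>0$ small, a *plumbing map*.

Plumbing does not change the family near the existing nodes, so plumbing maps are transverse to all boundary strata. At $\varepsilon=0$ one gets the nodal gluing map. The normal derivative there is $\partial_z\otimes\partial_w$ at each new node.

### Stability for smooth curves

Put $\mathcal F^{sm}=\Omega_0^\infty MTSO(2)$. This space is simply connected. We use two known results, for $g\ge1$.

**(H)** *Every plumbing map $\mathcal M^r_{g,n}\to\mathcal M^{r'}_{g',n}$ is $2g/3$-acyclic.*

This is Harer stability, with the range due to Boldsen and Randal-Williams. See [Wa, Theorems 1.1 and 1.2] and the discussion of punctures that follows them.

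**(MW)** *The Madsen–Tillmann map and the tangent lines give a $2g/3$-acyclic map $\mathcal M^r_{g,n}\to\mathcal F^{sm}\times BU(1)^n$.*

For $n=0$ this is [MW] together with Harer stability. The general case follows by taking fibres over $BU(1)^n$; compare [BT].

## 3. The spectrum $\mathbf F$

Let $W=\mathbb C^2$ be the standard representation of $J$. The map $q:W\to L$, $q(x,y)=xy$, is equivariant. For $w\neq0$ the derivative $dq_w$ is onto. Its kernel is therefore a line bundle on $S(W)_{hJ}$, stably isomorphic to $W-L$. Use the classifying map of this line bundle to form the homotopy pushout
$$\mathcal B=BU(1)\cup_{S(W)_{hJ}}D(W)_{hJ}.$$
The bundles $\gamma$ and $W-L$ glue to a virtual bundle $\theta$ on $\mathcal B$. Define
$$\mathbf F=\mathcal B^{-\theta},\qquad\mathcal F=\Omega_0^\infty\mathbf F.$$

The complement of the zero section $BJ\subset\mathcal B$ is equivalent to $BU(1)$, and $BU(1)^{-\gamma}=MTSO(2)$. The quotient Thom spectrum is $BJ^{W-(W-L)}=\Sigma^\infty T_\circ$. This gives (1). Since $T_\circ$ is simply connected, we obtain a fibre sequence of simply connected infinite loop spaces
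$$\mathcal F^{sm}\to\mathcal F\to QT_\circ. \tag{3}$$

A *nodal family* is a proper $C^\infty$ family $\pi:E\to X$ of nodal Riemann surfaces with the following local structure. Away from the nodes, $\pi$ is a submersion. Near a node it has the form $(x,y,u)\mapsto(xy,u)$, with $x,y$ holomorphic on fibres. Universal curves are examples.

The nodes form a submanifold $S\subset E$. Along $S$, the kernel of $d\pi$ is the sum $W_S$ of the tangent lines of the two branches. It has structure group $J$. The Hessian identifies the cokernel of $d\pi$ with the associated line bundle $L_S$. Thus $S\to X$ is a proper immersion with normal bundle $L_S$. Put $X^{sm}=X\smallsetminus\pi(S)$.

**Lemma 3.1.** *A nodal family determines a homotopy class of maps of pairs*
$$\alpha:(X,X^{sm})\to(\Omega^\infty\mathbf F,\ \Omega^\infty MTSO(2)),$$
*natural under transverse base change, with the following properties.*

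*(a) On $X^{sm}$ it is the Madsen–Tillmann map. The induced map $X/X^{sm}\to QT_\circ$ is the Pontrjagin–Thom map of $S\to X$.*

*(b) Let $R,R'$ be compact surfaces with the same boundary. Replacing a trivial subfamily $X\times R$ by $X\times R'$ changes $\alpha:X\to\Omega^\infty\mathbf F$, up to homotopy, by adding a constant.*

*Proof.* Identify a neighbourhood of $S$ with a disc bundle in $W_S$. Over it, write $TE=TS\oplus W_S$ and $\pi^*TX=TS\oplus L_S$. At a normal vector $w$,
$$d\pi=\begin{pmatrix}1+O(|w|)&O(|w|)\\O(|w|)&dq_w+O(|w|^2)\end{pmatrix}.$$
Along the linear homotopy from $d\pi$ to $\operatorname{diag}(1,dq_w)$, the Schur complement is $dq_w+O(|w|^2)$. This is onto for small $w\ne0$, because $dq_w\,dq_w^*=|w|^2$.

We can therefore deform $d\pi$ near $S$, through bundle maps that are onto away from $S$, until it equals $\operatorname{diag}(1,dq_w)$ on a smaller tube. Classify the kernel outside this tube, and classify $W_S$ inside it. This gives a map $c:E\to\mathcal B$ and an isomorphism $c^*\theta\cong TE-\pi^*TX$. The map $c$ is transverse to $BJ$, with preimage $S$. Any two choices are connected by applying the same construction over $X\times[0,1]$.

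Compose the collapse map of $\pi$ with the map of Thom spectra induced by $c$, and let $\alpha$ be the adjoint. Over $X^{sm}$ this is the definition of the Madsen–Tillmann map. Passing to the quotient $T_\circ$ collapses further onto the tube around $S$. Compatibility of collapse maps with composition gives (a).

For (b), write $E=E_0\cup(X\times R)$. Embed $E$ over $X$ so that $E_0$ lies in a left half-space and $R$ lies in the right half-space. Take the embedding of $R$ to be independent of the point of $X$, and the whole embedding to be cylindrical near the dividing hyperplane. Use the coordinate normal to that hyperplane as a loop coordinate. Then $\alpha$ is the concatenation of a family of paths determined by $E_0$ with one fixed path determined by $R$. Replacing $R$ by $R'$ multiplies it by a fixed loop. ∎

When $X$ is connected, we translate $\alpha$ by a point of $\Omega^\infty MTSO(2)$ so that it lands in $(\mathcal F,\mathcal F^{sm})$.

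## 4. A comparison lemma

Let $V\to B$ be a complex vector bundle of real rank $c>0$ over a connected space, and put $T=B^V$. Let $f:D\to X$ be a proper immersion with a bundle map from its normal bundle to $V$. Assume that $f$ is *self-transverse*: the branches through each point are in general position.

Let $Z_m\subset X$ be the locus of points with exactly $m$ preimages. It is a submanifold of codimension $cm$, with a map $Z_m\to(B^m)_{h\Sigma_m}$. Let $F_m$ be the homotopy fibre of this map over a point $(b,\dots,b)$.

A nonzero vector in $V_b$, used in all $m$ normal summands, pushes $F_m$ off all the branches. This defines
$$\sigma_m:F_m\to Z_0,$$
with $\sigma_0$ the identity. Let $\phi:X/Z_0\to QT$ be the Pontrjagin–Thom map.

**Lemma 4.1.** *Let $Y'\to Y\to QT$ be a fibre sequence. Let $\Phi:(X,Z_0)\to(Y,Y')$ be a map of pairs for which the induced map $X/Z_0\to QT$ is homotopic to $\phi$. If $\Phi\sigma_m:F_m\to Y'$ is $(\rho-cm)$-acyclic for all $m\ge0$, then $\Phi:X\to Y$ is $\rho$-acyclic.*

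*Proof.* Model $QT$ by the space $\mathcal C$ of finite subsets of $\mathbb R^\infty$ with labels in $V$, in which a point disappears when its label goes to infinity [Se].

In this model $\phi$ has the following description [KS]. Embed $D$ in $\mathbb R^\infty$ and choose an immersed tubular neighbourhood of $f$. Send $x\in X$ to the set of $d\in D$ whose normal disc contains $x$, and label each such $d$ by the normal coordinate of $x$.

Let $\mathcal C_m$ consist of the configurations with exactly $m$ zero labels. Then $\phi^{-1}(\mathcal C_m)=Z_m$, and the sets $\mathcal C_{\le m}$ form an open exhaustion of $\mathcal C$. Scaling the nonzero labels to infinity shows that $\mathcal C_m\simeq(B^m)_{h\Sigma_m}$. In particular, $\mathcal C_0$ is contractible.

We may therefore assume that $p:Y\to\mathcal C$ is a fibration and that $Y'=p^{-1}(\mathcal C_0)$. By homotopy lifting we may also assume that $p\Phi=\phi$. Filter $X$ and $Y$ by the preimages of the sets $\mathcal C_{\le m}$. It suffices to show that $\Phi$ is $\rho$-acyclic on each filtration quotient. For $m=0$ this is a hypothesis, so let $m\geq1$.

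List the norms of the labels of a configuration as $r_1\le r_2\le\cdots$, padded by $\infty$. Put $U=\{r_m<r_{m+1}\}$. Setting the $m$ smallest labels to zero makes $U$ a bundle over $\mathcal C_m$, with fibre a product of $m$ open $c$-discs. The subset $U^\circ=U\cap\mathcal C_0$ is the corresponding bundle of products of punctured discs.

By self-transversality, the $m$ normal coordinates give a tubular neighbourhood $\mathcal N\subset\phi^{-1}(U)$ of $Z_m$, which is again a bundle of products of discs. Put $\mathcal N^\circ=\mathcal N\cap Z_0$. On normal directions $\phi$ is an isomorphism preserving the $m$ summands. This has two consequences.

First, the Thom classes correspond. By excision and the Thom isomorphism, it suffices to show that $\mathcal N\to p^{-1}(U)$ is $(\rho-cm)$-acyclic. We can check this on homotopy fibres over a point $u\in U^\circ$.

Second, the square
$$\begin{array}{ccc}\mathcal N^\circ&\to&\mathcal N\\ \downarrow&&\downarrow\\ U^\circ&\to&U\end{array}$$
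is homotopy cartesian. Indeed, both horizontal homotopy fibres are $(S^{c-1})^m$, and $\phi$ identifies them. Hence
$$F_m\simeq\operatorname{hofib}_u(\mathcal N\to U)\simeq\operatorname{hofib}_u(\mathcal N^\circ\to U^\circ).$$
The projection of the last space to $\mathcal N^\circ\subset Z_0$ is $\sigma_m$. Paths in $U^\circ$ stay in $\mathcal C_0$, so the map on fibres $F_m\to p^{-1}(u)\simeq p^{-1}(\mathcal C_0)$ is homotopic to $\Phi\sigma_m$. This is $(\rho-cm)$-acyclic by hypothesis. ∎

In our applications, $F_m$ is a moduli stack with additional framed points, and $F_m\to Z_m$ is a nodal gluing map. By the formula for the normal derivative in §2, $\sigma_m$ is homotopic in $Z_0$, on each compact subset, to the corresponding plumbing map. The two maps therefore agree on homology, and we identify them.

## 5. Irreducible curves

The limiting form of the next result was announced by Galatius and Eliashberg [GE]. We need it with a range, and give a proof.

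**Theorem 5.1.** *For $g\ge1$, the map $\mathcal I^r_{g,n}\to\mathcal F\times BU(1)^n$ given by $\alpha$ and the tangent lines is $2g/3$-acyclic.*

*Proof.* Apply Lemma 4.1 to the immersion of the locus of nodes, with $c=2$, and to the fibre sequence
$$\mathcal F^{sm}\times BU(1)^n\to\mathcal F\times BU(1)^n\to QT_\circ.$$
The immersion is self-transverse because nodes can be smoothed independently. Lemma 3.1(a) gives the required map of pairs. We have
$$Z_m=[\mathcal M^r_{g-m,n+2m}/(\Sigma_2\wr\Sigma_m)],\qquad F_m\simeq\mathcal M^{r+2m}_{g-m,n},$$
and $\sigma_m$ plumbs the $2m$ new framed points in pairs.

For $m<g$, the map $\Phi\sigma_m$ is $2(g-m)/3$-acyclic by (H) and (MW). This suffices, since $2(g-m)/3\ge2g/3-2m$. For $m\ge g$ the required condition is vacuous. ∎

## 6. Proof of Theorem A

### Bubbles

Consider a curve in $\overline{\mathcal M}^r_{g,n}$, $r\ge1$, whose marked points all lie on one irreducible component. Call this component the *root*. The *bubbles* are the connected components of the union of the other irreducible components. Treating each bubble as a single piece is in the spirit of Pikaart's partition [Pi].

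Let $E$ be a connected subcurve not containing the root. It has a type $(h,k)$, where $h$ is its genus and $k$ is the number of points in which it meets the rest of the curve. The degree $2h-2+k$ equals $\deg(\omega_C|_E)$.

A finite set $\mathcal T$ of types is *saturated* if, together with $(h,k)$, it contains every type of genus at most $h$ and strictly smaller degree. Every finite set of types lies in a saturated one. Removing an element of maximal degree preserves saturation.

For saturated $\mathcal T$, let $X^r_{g,n}(\mathcal T)$ be the stack of curves as above whose bubbles all have types in $\mathcal T$. Thus $X^r_{g,n}(\emptyset)=\mathcal I^r_{g,n}$.

**Lemma 6.1.** *Let $C\in X^r_{g,n}(\mathcal T)$, and let $E\subset C$ be a connected subcurve not containing the root. Then the type of $E$ lies in $\mathcal T$. If this type has maximal degree in $\mathcal T$, then $E$ is a bubble. Moreover, $X^r_{g,n}(\mathcal T)$ is open in $\overline{\mathcal M}^r_{g,n}$.*

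*Proof.* The subcurve $E$ lies in a bubble $E'$, whose genus is at least that of $E$. By stability, $\omega_C$ has positive degree on each component of $E'$. So $E$ has smaller degree than $E'$ unless $E=E'$. This proves the first two claims.

Each bubble of a curve near $C$ specializes to a connected subcurve of $C$ that has the same type and does not contain the root. This proves openness. ∎

Fix $H\ge3$ such that $h\le H$ for all $(h,k)\in\mathcal T$. A bubble of type $(h,k)$ contributes $h+k-1$ to the genus, and
$$h+k-1\le Hk. \tag{4}$$

**Lemma 6.2.** *For $g\ge1$, every plumbing map $X^r_g(\mathcal T)\to X^1_{g'}(\mathcal T)$ is $2g/H$-acyclic.*

*Proof.* Partition both stacks according to the datum $\beta$ consisting of the number $\ell$ of self-nodes of the root and the multiset $\{(h_j,k_j)\}$ of types of the bubbles.

Smoothing a node away from the root does not change $\beta$. Smoothing a node on the root strictly lowers the pair (total degree of the bubbles, $\ell$) in the lexicographic order. This pair therefore defines filtrations of both stacks by open substacks. Their successive differences are disjoint unions of smooth pieces $Z_\beta$.

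Put
$$b=\ell+\sum k_j,\qquad d=\ell+\sum(h_j+k_j-1),\qquad K=2\ell+\sum k_j.$$
The piece $Z_\beta$ has complex codimension $b$, and $d\le Hb$ by (4). In the source,
$$Z_\beta=\Big[\Big(\mathcal M^r_{g-d,K}\times\prod_j\overline{\mathcal M}_{h_j,k_j}\Big)\Big/G_\beta\Big].$$
Here $G_\beta$ is the finite group that permutes the self-nodes and their branches, the bubbles of equal type, and the attaching points of each bubble. The target has the same description, with $(g',1)$ in place of $(g,r)$.

Plumbing preserves $\beta$ and is transverse to the pieces. By the Thom isomorphism, it suffices to show that it is $(2g/H-2b)$-acyclic on $Z_\beta$.

If $d\ge g$ this is vacuous. If $d<g$, apply (H) on fibres over $[\prod_j\overline{\mathcal M}_{h_j,k_j}/G_\beta]$. It shows that the map on $Z_\beta$ is $2(g-d)/3$-acyclic, and
$$2(g-d)/3\ \ge\ 2(g-d)/H\ \ge\ 2g/H-2b.\qquad∎$$

### The comparison map

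For a type $t=(h,k)$, put $d=h+k-1$ and consider the gluing immersion
$$\xi_t:D_t=[(\overline{\mathcal M}^1_{g-d,k}\times\overline{\mathcal M}_{h,k})/\Sigma_k]\longrightarrow\overline{\mathcal M}^1_g.$$
Here $D_t$ is empty if the first factor has negative genus or is unstable. The fibre over $C$ is the set of connected subcurves of type $t$ that do not contain the root and have connected complement.

Remembering the second factor and the $k$ tangent lines of the first gives a map $D_t\to B_t$. It pulls $V_t$ back to the normal bundle of $\xi_t$. We obtain a Pontrjagin–Thom map
$$\phi_t:\overline{\mathcal M}^1_g\to QT_t.$$
For $k=1$ these refine the maps that [EG] associates with separating divisors. Put
$$\Phi_{\mathcal T}=\big(\alpha,(\phi_t)_{t\in\mathcal T}\big):\ \overline{\mathcal M}^1_g\longrightarrow Y_{\mathcal T}:=\mathcal F\times\prod_{t\in\mathcal T}QT_t.$$

**Theorem 6.3.** *Let $\mathcal T$ be saturated, and suppose that all its types have genus at most $H$, where $H\ge3$. For $g\ge1$, the map $\Phi_{\mathcal T}:X^1_g(\mathcal T)\to Y_{\mathcal T}$ is $2g/H$-acyclic.*

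*Proof.* We induct on $|\mathcal T|$. The case $\mathcal T=\emptyset$ is Theorem 5.1. Otherwise choose $t=(h,k)\in\mathcal T$ of maximal degree. Put $\mathcal T'=\mathcal T\smallsetminus\{t\}$ and $d=h+k-1$.

Restrict $\xi_t$ over $X=X^1_g(\mathcal T)$. By Lemma 6.1, its branches through a curve correspond exactly to the bubbles of type $t$. Different bubbles are attached along disjoint sets of nodes. The restricted immersion is therefore self-transverse, of real codimension $2k$.

Its multiple point loci are
$$Z_m=\Big[\big(X^1_{g-md,\,mk}(\mathcal T')\times(\overline{\mathcal M}_{h,k})^m\big)\big/(\Sigma_k\wr\Sigma_m)\Big].$$
In particular $Z_0=X^1_g(\mathcal T')$. Choose a base point of $B_t$ whose underlying curve $R$ is smooth. Then
$$F_m\simeq X^{1+mk}_{g-md}(\mathcal T'),$$
and $\sigma_m$ plumbs on $m$ copies of $R$.

Apply Lemma 4.1 to $\Phi_{\mathcal T}=(\Phi_{\mathcal T'},\phi_t)$ and the product fibration $Y_{\mathcal T'}\to Y_{\mathcal T}\to QT_t$. We need $\Phi_{\mathcal T'}\sigma_m$ to be $(2g/H-2km)$-acyclic. By (4),
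$$2g/H-2km\le2(g-md)/H.$$
If $md\ge g$ there is nothing to prove. If $md<g$, then $\sigma_m$ is $2(g-md)/H$-acyclic by Lemma 6.2, and $\Phi_{\mathcal T'}$ is $2g/H$-acyclic on $Z_0$ by induction. ∎

### Passing to the limit

Let $s:\overline{\mathcal M}^1_g\to\overline{\mathcal M}^1_{g+1}$ plumb on the fixed two-pointed curve of genus one, with a fixed framing at its free point. The nodal stabilization of §1 factors as
$$\overline{\mathcal M}_{g,1}\to\overline{\mathcal M}^1_{g+1}\to\overline{\mathcal M}_{g+1,1}.$$
Letting $\varepsilon\to0$ shows that $s$ is homotopic to the composite $\overline{\mathcal M}^1_g\to\overline{\mathcal M}_{g,1}\to\overline{\mathcal M}^1_{g+1}$. The two sequences are thus interleaved, and $\overline{\mathcal M}_\infty$ is the telescope of the maps $s$.

Let $Y=\operatorname{colim}_{\mathcal T}Y_{\mathcal T}$. This is the right side of Theorem A. For each $g$ only finitely many $D_t$ are nonempty, so $\alpha$ and all the $\phi_t$ define a map $\Phi_g:\overline{\mathcal M}^1_g\to Y$.

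By Lemma 3.1(b) and our normalization of components, $\alpha s\simeq\alpha$. The map $s$ is transverse to $\xi_t$ and changes only the root, away from its nodes. It therefore pulls $\xi_t$ back to $\xi_t$, compatibly with the maps to $(B_t,V_t)$. Hence $\phi_ts\simeq\phi_t$. Choosing these homotopies gives a map $\Phi:\overline{\mathcal M}_\infty\to Y$.

If $t\notin\mathcal T$, the image of $\xi_t$ misses $X^1_g(\mathcal T)$ by Lemma 6.1. So the restriction of $\Phi_g$ to $X^1_g(\mathcal T)$ is homotopic to $\Phi_{\mathcal T}$ followed by the inclusion $Y_{\mathcal T}\subset Y$. By Theorem 6.3, $\Phi$ induces
$$H_*(\overline{\mathcal M}_\infty)=\operatorname*{colim}_{\mathcal T}\operatorname*{colim}_gH_*(X^1_g(\mathcal T))\xrightarrow{\ \cong\ }\operatorname*{colim}_{\mathcal T}H_*(Y_{\mathcal T})=H_*(Y).$$

Each stack $\overline{\mathcal M}_{g,n}$ is simply connected. Indeed, the pure mapping class group surjects onto its fundamental group and is generated by Dehn twists, which are meridians of boundary divisors. So $\overline{\mathcal M}_\infty$ is simply connected, as is $Y$. Whitehead's theorem completes the proof of Theorem A. ∎

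## 7. Proof of Theorem C

Fix $N\ge2$. Call an irreducible component of a stable curve *big* if its arithmetic genus is at least $N$.

An *$N$-graph* is a stable graph $\Gamma$ without loops, with vertices coloured black or white, such that:

- every black vertex has genus at least $N$;
- no edge joins two white vertices.

Automorphisms preserve colours and genera, and fix the legs. Write $g_v$ for the genus of a vertex $v$, and $n_v$ for its valence, including legs.

Every stable curve has an $N$-graph. The black vertices are its big components. The white vertices are the connected components of the union of its other irreducible components. The edges are the nodes joining distinct pieces. Let $Z_\Gamma\subset\overline{\mathcal M}_{g,n}$ be the locus of curves with $N$-graph $\Gamma$.

Define
$$\mathcal S_\Gamma=\prod_{v\text{ black}}\big(\mathcal F\times BU(1)^{n_v}\big),\qquad\mathcal W_\Gamma=\prod_{w\text{ white}}\overline{\mathcal M}_{g_w,n_w}.$$
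Let $\mathcal W'_\Gamma\subset\mathcal W_\Gamma$ be the open substack where at least one of the curves has a big component.

Each half-edge of $\Gamma$ gives a line bundle on $\mathcal S_\Gamma\times\mathcal W_\Gamma$. Let $\nu_\Gamma$ be the sum, over the edges, of the tensor products of the two line bundles. Define
$$E_\Gamma=\big((\mathcal S_\Gamma\times\mathcal W_\Gamma)_{h\operatorname{Aut}\Gamma}\big)^{\nu_\Gamma}\Big/\big((\mathcal S_\Gamma\times\mathcal W'_\Gamma)_{h\operatorname{Aut}\Gamma}\big)^{\nu_\Gamma}.$$

**Step 1: the map.** Write $X=\overline{\mathcal M}_{g,n}$, and consider the gluing immersion
$$\xi_\Gamma:D_\Gamma=\Big[\prod_v\overline{\mathcal M}_{g_v,n_v}\Big/\operatorname{Aut}\Gamma\Big]\to X.$$
Let $A_\Gamma\subset D_\Gamma$ be the closed substack where no white curve has a big component.

The map of Theorem 5.1 is defined on all of $\overline{\mathcal M}_{g_v,n_v}$, not just on the irreducible locus. Constructing it on the quotient stack by $\Sigma_{n_v}$ makes it equivariant, with trivial action on $\mathcal F$. Fix one such map for each pair $(g_v,n_v)$. Applying these maps at the black vertices gives
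$$D_\Gamma\to(\mathcal S_\Gamma\times\mathcal W_\Gamma)_{h\operatorname{Aut}\Gamma}.$$
This pulls $\nu_\Gamma$ back to the normal bundle of $\xi_\Gamma$. Composing with (2) gives a stable map
$$\Psi_\Gamma:X/(X\smallsetminus\xi_\Gamma(A_\Gamma))\to E_\Gamma.$$
After precomposition with the quotient map from $X_+$, these are the components of the map in Theorem C.

**Step 2: a filtration.** Put
$$\mu(\Gamma)=\sum_{v\text{ black}}(2g_v-2+n_v)^2.$$
For a curve $C$, let $\mu(C)$ be the value on its $N$-graph. It is the sum of the squares of the degrees of $\omega_C(\sum p_j)$ on the big components.

These degrees are positive on all components, and add when components merge. A component that absorbs a big component is big. So $\mu$ does not decrease when a node is smoothed, and $U_j=\{\mu\ge j\}$ is open.

Suppose $C$ is the image of a point of $A_\Gamma$. All big components of $C$ lie in the black curves. Hence $\mu(C)\le\mu(\Gamma)$, with equality exactly when every black curve is irreducible. In that case $C\in Z_\Gamma$, and the given decomposition of $C$ is its canonical one.

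For $j=\mu(\Gamma)$ we conclude:

- $\xi_\Gamma(A_\Gamma)$ misses $U_{j+1}$;
- $\xi_\Gamma(A_\Gamma)\cap U_j=Z_\Gamma$, so $Z_\Gamma$ is closed in $U_j$;
- each point of $Z_\Gamma$ has exactly one preimage in $A_\Gamma$.

**Step 3: the filtration quotients.** By the first of these statements, the $\Psi_\Gamma$ give maps of cofibre sequences of spectra
$$\begin{array}{ccccc}U_j/U_{j+1}&\to&X/U_{j+1}&\to&X/U_j\\ \downarrow&&\downarrow&&\downarrow\\ \bigvee_{\mu(\Gamma)=j}E_\Gamma&\to&\bigvee_{\mu(\Gamma)\le j}E_\Gamma&\to&\bigvee_{\mu(\Gamma)<j}E_\Gamma.\end{array}$$
We have $U_0=X$, and $U_j=\emptyset$ for large $j$. So it suffices to show that each left vertical map is $2N/3$-acyclic.

The set $U_j\smallsetminus U_{j+1}$ is the disjoint union of the closed sets $Z_\Gamma$ with $\mu(\Gamma)=j$. By excision, the left vertical map is the wedge of the maps
$$U_j/(U_j\smallsetminus Z_\Gamma)\to E_\Gamma. \tag{5}$$

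Let $D^\circ_\Gamma\subset D_\Gamma$ be the open substack where all black curves are irreducible. It is contained in $\xi_\Gamma^{-1}(U_j)$, and it contains $A_\Gamma\cap\xi_\Gamma^{-1}(U_j)$. So (5) factors as
$$U_j/(U_j\smallsetminus Z_\Gamma)\longrightarrow(D^\circ_\Gamma)^{\nu_\Gamma}/(D^\circ_\Gamma\smallsetminus A_\Gamma)^{\nu_\Gamma}\longrightarrow E_\Gamma.$$
The first map is an equivalence, by the third statement in Step 2 and the remark after (2).

The second map is obtained from
$$\prod_{v\text{ black}}\mathcal I_{g_v,n_v}\to\mathcal S_\Gamma$$
by taking the product with the pair $(\mathcal W_\Gamma,\mathcal W'_\Gamma)$, then homotopy orbits, and then Thom spaces. Since all black genera are at least $N$, it is $2N/3$-acyclic by Theorem 5.1. ∎

## 8. Proof of Theorem B

Take $N=\lfloor3(i+1)/2\rfloor+1$. Then $i+1<2N/3$, so Theorem C gives
$$H_i(\overline{\mathcal M}_{g,n};\mathbb Z)\cong\bigoplus_\Gamma\widetilde H_i(E_\Gamma;\mathbb Z). \tag{6}$$

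The homology of $(\mathcal W_\Gamma,\mathcal W'_\Gamma)$ vanishes below the real codimension of $\mathcal W_\Gamma\smallsetminus\mathcal W'_\Gamma$. This closed set is a union of boundary strata, and the real codimension of a stratum is twice its number of nodes. The Thom isomorphism shifts degrees by a further two for each edge of $\Gamma$. Therefore
$$\widetilde H_{\le i}(E_\Gamma)=0\quad\text{unless $Z_\Gamma$ contains a curve with at most $e=\lfloor i/2\rfloor$ nodes.} \tag{7}$$
Call $\Gamma$ *relevant* if $Z_\Gamma$ contains such a curve.

Let $N\le a_1<\dots<a_s$ be the distinct genera of the black vertices of $\Gamma$. Let $\Pi_j$ be the set of black vertices of genus $a_j$. The *shape* of $\Gamma$ is obtained by forgetting the numbers $a_j$ and remembering the ordered partition $(\Pi_1,\dots,\Pi_s)$.

The group $\operatorname{Aut}\Gamma$, the space $E_\Gamma$ and relevance all depend only on the shape. There are finitely many relevant shapes, because a curve with at most $e$ nodes has at most $e+1$ components, and those that are not big have genus less than $N$. Each $E_\Gamma$ has finitely generated homology in each degree.

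It remains to count the graphs of a given relevant shape. Put
$$m_j=|\Pi_j|+\dots+|\Pi_s|,\qquad g_0=g-\sum_{v\text{ black}}g_v.$$
These numbers depend only on the shape. Isomorphism classes of graphs of this shape correspond to sequences $N\le a_1<\dots<a_s$. The number of genus $g$ is therefore the coefficient of $z^g$ in
$$\frac{z^{\,g_0+Nm_1+m_2+\dots+m_s}}{(1-z^{m_1})\cdots(1-z^{m_s})}. \tag{8}$$
When $s=0$, this is read as $z^{g_0}$, with $m_1=0$.

We have $e+1\ge m_1>\dots>m_s\ge1$. Once $g$ exceeds the degree of the rational function (8), its coefficients are thus given by a quasi-polynomial of degree at most $e$ and period dividing $\operatorname{lcm}(1,\dots,e+1)$. The degree of (8) is $g_0+(N-1)m_1$.

Choose a curve in $Z_\Gamma$ with at most $e$ nodes, and let $u\le e+1$ be its number of components. The genus formula gives
$$g_0\le(N-1)(u-m_1)+(e+1-u).$$
Hence
$$g_0+(N-1)m_1\le(N-1)(e+1)\le\tfrac34(i+1)(i+2).$$
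This proves the stated formula, with one group $A_a=\widetilde H_i(E_\Gamma)$ for each relevant shape. The uniform bound on torsion follows, since only finitely many genera are excluded.

By the Hurewicz theorem, Theorem C and (7) are connectivity statements about spectra. The proof therefore applies to every connective homology theory of finite type. ∎

**Remark 8.1.** The degree bound is attained when $i=2e$. Each tree with $e+1$ black vertices of distinct genera contributes $\mathbb Z$ to (6), and the number of such trees grows like $g^e$.

Next fix a type $(h,k)$ and a degree $j$, and take $N$ large. A star with a white centre of type $(h,k)$ and black leaves of distinct genera has no nontrivial automorphisms, and has $\mathcal W'_\Gamma=\emptyset$. So $H_j(\overline{\mathcal M}_{h,k};\mathbb Z)$ is a direct summand of $H_{j+2k}(\overline{\mathcal M}_{g,n};\mathbb Z)$ for all large $g$.

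## 9. Proof of Theorem D

**Part 1.** The family of conics
$$\{xy=tz^2\}\subset\mathbb P(W\oplus\mathbb C)\times L\longrightarrow L$$
is a $J$-equivariant nodal family. It gives a map $BJ\simeq L_{hJ}\to\mathcal F$. By Lemma 3.1(a), the composite to $QT_\circ$ is the zero section $BJ\to T_\circ\subset QT_\circ$.

Since $\operatorname{char}\Bbbk\ne2$, we have $H^*(BJ;\Bbbk)=\Bbbk[c_1,c_2]$. The Euler class $c_1$ of $L$ is not a zero divisor, so the zero section is onto on homology. The image of $H_*(\mathcal F;\Bbbk)\to H_*(QT_\circ;\Bbbk)$ therefore contains $H_*(T_\circ;\Bbbk)$.

This image is closed under products and Dyer–Lashof operations, so it is everything [CLM, Chapter I]. The Serre spectral sequence of (3) is a spectral sequence of $H_*(\mathcal F^{sm};\Bbbk)$-modules, and its $E^2$-page is generated by the base. Hence it collapses. Together with Theorem A, this gives the tensor product formula.

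It also shows that $\mathcal F^{sm}\to\mathcal F$ is injective on $\Bbbk$-homology. The map $\mathcal M_{g,n}\to\mathcal F\times BU(1)^n$ factors through $\overline{\mathcal M}_{g,n}$, so the injectivity statement follows from (MW).

(In characteristic $2$, the Euler class of $L$ is a transfer from the double cover $BU(1)^2\to BJ$, and so is a zero divisor. This corrects a calculation in §5 of the 2007 preprint version of [EG].)

**Part 2.** We use Ebert's computation [Eb]:
$$H_2(\mathcal F^{sm})=\mathbb Z,\qquad H_3(\mathcal F^{sm})=\mathbb Z/12,\qquad\pi_3(\mathcal F^{sm})=\mathbb Z/24.$$
Also $H_3(QT_\circ)=H_3(T_\circ)=H_1(BJ)=\mathbb Z/2$. The Serre spectral sequence of (3) gives $|H_3(\mathcal F)|\le24$.

Apply (6) with $i=3$ and $N=7$. By (7), only graphs of curves with at most one node contribute. For $g\ge13$ such a curve has a big component. There are two cases.

- A single black vertex contributes $H_3(\mathcal F\times BU(1)^n)=H_3(\mathcal F)$.
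- A relevant graph with one edge has $\mathcal W'_\Gamma=\emptyset$. Since $\mathcal S_\Gamma\times\mathcal W_\Gamma$ is simply connected, it contributes $H_1(B\operatorname{Aut}\Gamma)$. This is $\mathbb Z/2$ if $n=0$ and both vertices have genus $g/2$, and zero otherwise.

By Mumford's relation [Mu], $\lambda_1^2-2\lambda_2$ is torsion. Pull it back along a map $\overline{\mathcal M}_{1,1}\to\overline{\mathcal M}_{g,n}$ that attaches a fixed curve. The result is $\lambda_1^2$. As $\overline{\mathcal M}_{1,1}$ is the weighted projective stack $\mathcal P(4,6)$, its cohomology ring is $\mathbb Z[\lambda_1]/(24\lambda_1^2)$. So the order of $\lambda_1^2-2\lambda_2$ is divisible by $24$.

The torsion of $H^4$ is isomorphic to that of $H_3$. Taking $n=1$, we conclude that $H_3(\mathcal F)=\mathbb Z/24$. This proves the first two claims.

Finally, by (MW) and Theorem 5.1, the map $H_3(\mathcal M_{g,n})\to H_3(\mathcal I_{g,n})$ is a homomorphism $\mathbb Z/12\to\mathbb Z/24$. Every such homomorphism vanishes after tensoring with $\mathbb F_2$. Since $H_2(\mathcal M_{g,n})$ is torsion-free, the last claim follows.

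**Part 3.** For $k\ge2$ the space $T_{h,k}$ is $3$-connected. Each of $T_\circ$ and $T_{h,1}$ is the Thom space of a line bundle that has degree one on some $2$-sphere in the base. Its bottom cell therefore extends to a map from $\mathbb{CP}^2$, and is annihilated by the Hopf map $\eta$. Hence $\pi_3^s=H_3$ for these spaces, which gives
$$\pi_3^s(T_\circ)=\mathbb Z/2,\qquad\pi_3^s(T_{h,1})=0.$$

Put $\pi=\pi_3(\overline{\mathcal M}_\infty)$. By Theorem A, $\pi=\pi_3(\mathcal F)$ and $H_3(\overline{\mathcal M}_\infty)=H_3(\mathcal F)=\mathbb Z/24$. By (3), $|\pi|\le48$. Consider Whitehead's exact sequence
$$H_4(\overline{\mathcal M}_\infty)\to H_4(K(\pi_2,2))\to\pi\to\mathbb Z/24\to0,$$
where $\pi_2=\pi_2(\overline{\mathcal M}_\infty)$.

The map $\lambda_1:\pi_2\to\mathbb Z$ is onto, since it is already onto for $\overline{\mathcal M}_{1,1}$. If $\pi\to\mathbb Z/24$ were injective, then $\lambda_1^2$ would take the value $1$ on some class in $H_4(\overline{\mathcal M}_\infty)$. This contradicts the rational equality $\lambda_1^2=2\lambda_2$. Hence $|\pi|=48$, and $\pi_3(\mathcal F^{sm})=\mathbb Z/24$ injects into $\pi$.

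The element $12$ of this subgroup has zero Hurewicz image, because $H_3(\mathcal F^{sm})=\mathbb Z/12$. It therefore generates the kernel of $\pi\to\mathbb Z/24$. Since it lies in $2\pi$, the group $\pi/2\pi$ is cyclic. Thus $\pi\cong\mathbb Z/48$. ∎
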